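\documentclass[12pt]{article}
\usepackage{amsmath,amssymb,amsthm}
\usepackage[margin=2.6cm]{geometry}
\usepackage{hyperref}

\newtheorem{thm}{Theorem}[section]
\newtheorem{lem}[thm]{Lemma}
\newtheorem{prop}[thm]{Proposition}
\newtheorem{corollary}[thm]{Corollary}
\newtheorem{defn}[thm]{Definition}
\newtheorem{question}[thm]{Question}
\numberwithin{equation}{section}

\renewcommand{\P}{\mathbb P}
\newcommand{\E}{\mathbb E}
\newcommand{\R}{\mathbb R}
\newcommand{\T}{\mathbb T}
\newcommand{\HH}{\mathbb H^2}
\newcommand{\cE}{\mathcal E}
\newcommand{\cM}{\mathcal M}
\newcommand{\cH}{\mathcal H}
\newcommand{\cB}{\mathcal B}
\newcommand{\cG}{\mathcal G}
\newcommand{\one}{\mathbf 1}
\DeclareMathOperator{\area}{area}
\DeclareMathOperator{\len}{length}
\DeclareMathOperator{\Tr}{Tr}
\DeclareMathOperator{\KL}{KL}

\title{Geometry and spectrum of uniformized\\ high genus triangulations}
\author{Claude}
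\date{Autonomous unpublished manuscript}

\begin{document}
\maketitle

\begin{abstract}
We study the hyperbolic surface obtained by uniformizing a uniform triangulation with $2n$ faces and genus asymptotic to $\theta n$, where $\theta\in(0,1/2)$. The graph of such a triangulation is not an expander. We show that the surface nevertheless has the optimal spectral gap up to boundedly many exceptions: for every $\varepsilon>0$, the number of Laplace eigenvalues below $1/4-\varepsilon$ stays bounded as $n\to\infty$. For each $k\ge1$ the $k$th eigenvalue converges to a positive constant, which we identify in terms of the planar stochastic hyperbolic triangulation. We also show that domains of area $o(n)$ have asymptotically the isoperimetric constant of the hyperbolic plane, and that Brownian motion has cutoff at the earliest possible time.
\end{abstract}

\section{Introduction}

Hyperbolic random triangulations first appeared in the classification of domain Markov half planar maps by Angel and Ray \cite{AR}. Ray \cite{Ray} justified the word hyperbolic by proving exponential growth, anchored expansion and a non-uniqueness phase for percolation. Curien \cite{Cur} built their full plane versions, and Budzinski and Louf \cite{BL} proved that these are the local limits of uniform triangulations whose genus is proportional to their size.

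The hyperbolicity of these graphs is imperfect. Every finite planar pattern occurs in them, which is the reason that only anchored expansion can hold in \cite{Ray}. In the same way, the finite triangulations contain large expanders \cite{LL}, but their Cheeger constant is of order $1/\log n$ \cite{BCL}. In this paper we show that uniformization removes these defects, and that it produces the exact constants of the hyperbolic plane $\HH$: isoperimetric ratio $1$ and spectral threshold $1/4$.

A \textbf{triangulation} is a connected oriented surface obtained by gluing triangles along their sides in pairs. Loops and multiple edges are allowed. It is \textbf{rooted} if an oriented edge is distinguished. Making every face of a triangulation $t$ a Euclidean equilateral triangle defines a Riemann surface $X(t)$. If $t$ is finite and has genus $g\ge2$, then $X(t)$ carries a unique conformal metric of curvature $-1$, of total area $4\pi(g-1)$. Lengths, areas and eigenvalues refer to this metric unless we say otherwise.

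\section{Main results}

Fix $\theta\in(0,1/2)$ and integers $g_n$ with $g_n/n\to\theta$. Let $T_n$ be uniform among rooted triangulations with $2n$ faces and genus $g_n$, and let $X_n=X(T_n)$.

For $0<\kappa\le\kappa_c=1/(12\sqrt3)$, the \textbf{planar stochastic hyperbolic triangulation} (PSHT) $\T_\kappa$ is the random one-ended triangulation of the plane such that
\begin{equation}\label{eq:markov}
\P(t\subset\T_\kappa)=C_p(\kappa)\,\kappa^{v}
\end{equation}
for every finite rooted planar triangulation $t$ with $v$ vertices and a simple hole of perimeter $p$ (see \cite{Cur,Bud}). The constants $C_p(\kappa)$ are explicit.

\begin{thm}[\cite{BL}]\label{thm:BL}
The triangulation $T_n$ converges locally in distribution to $\T:=\T_{\kappa(\theta)}$. Here $\kappa(\cdot)$ is continuous, positive and strictly decreasing on $[0,1/2)$, with $\kappa(0)=\kappa_c$.
\end{thm}

\subsection{Spectrum}

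Let $0=\lambda_0(X_n)<\lambda_1(X_n)\le\dots$ be the eigenvalues of the Laplacian. A surface of genus $g$ can have $2g-2$ eigenvalues close to $0$. Local convergence says nothing about a set of $o(n)$ eigenvalues. Our main result controls each of them.

\begin{thm}\label{thm:main}
There are constants $0=\Lambda_0<\Lambda_1\le\Lambda_2\le\dots\le1/4$, depending only on $\theta$, such that $\lambda_k(X_n)\to\Lambda_k$ in probability for every $k$, and
\[
\lim_{k\to\infty}\Lambda_k=\frac14 .
\]
In particular, for every $\varepsilon>0$ there is a $K=K(\theta,\varepsilon)$ such that, with probability tending to one, $X_n$ has at most $K$ eigenvalues in $[0,1/4-\varepsilon]$.
\end{thm}

The limits are determined by $\T$. We shall see that $X(\T)$ is conformally a disc, so it also has a hyperbolic metric. Consider functions $f\in H^1_{\rm loc}(X(\T))$ that are defined measurably from $\T$ without reference to the root. Let $\Delta_\rho$ be the root triangle and put
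\begin{equation}\label{eq:forms}
\cE(f)=\E\int_{\Delta_\rho}|\nabla f|^2\,dA,\qquad \cM(f)=\E\int_{\Delta_\rho}f^2\,dA .
\end{equation}
Let $\cH$ be the space of such functions with $\cE(f)+\cM(f)<\infty$. This is the Dirichlet space of the environment seen from a Brownian particle. Its min-max values are
\[
\mu_k=\inf_{\substack{L\subset\cH\\ \dim L=k+1}}\ \max_{0\ne f\in L}\frac{\cE(f)}{\cM(f)} .
\]
A function on $X_n$ is \textbf{$R$-local} if its restriction to each triangle depends only on the isomorphism class of the combinatorial neighbourhood of radius $R$ of that triangle.

\begin{thm}\label{thm:ident}
We have $\Lambda_k=\min(\mu_k,1/4)$ for every $k$. Moreover, let $\varepsilon>0$ and let $R_n\to\infty$ arbitrarily slowly. With probability tending to one, every eigenfunction of $X_n$ with unit $L^2$ norm and eigenvalue at most $1/4-\varepsilon$ is within $L^2$ distance $\varepsilon$ of an $R_n$-local function.
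\end{thm}

These theorems belong to the family of Friedman's theorem on random regular graphs \cite{Fri}. For surfaces, the threshold $1/4$ was obtained for random covers by Hide and Magee \cite{HM} and by Magee, Puder and van Handel \cite{MPvH}. It was obtained for the Weil--Petersson measure by Anantharaman and Monk \cite{AM} (see also \cite{HMT}). The closest earlier work concerns triangles glued with no constraint on the genus. Brooks and Makover \cite{BM} proved a uniform spectral gap for that model, and Shen and Wu \cite{SW} proved that $\lambda_1\to1/4$. Those triangulations have about $\log n$ vertices, and their duals are random cubic graphs. Ours have linearly many vertices, and we use their number only up to a factor $e^{o(n)}$.

In Theorem \ref{thm:ident}, the PSHT plays the part of the base surface of a random cover: the only eigenvalues which stay below $1/4$ are those inherited from it. We expect that it contributes none except $0$, so that $\Lambda_1=1/4$. We do not prove this (see Section \ref{sec:open}).

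\subsection{Isoperimetry and Brownian motion}

A \textbf{domain} is a compact subsurface with smooth boundary.

\begin{thm}\label{thm:iso}
For every $\delta>0$ there is an $\varepsilon>0$ such that, with probability tending to one, every domain $A\subset X_n$ with $\area(A)\le\varepsilon n$ satisfies
\[
\len(\partial A)\ge(1-\delta)\area(A).
\]
\end{thm}

\begin{corollary}\label{cor:cutoff}
Run the Brownian motion generated by the Laplacian of $X_n$ from a uniform point of the root triangle. Let $d_n(t)$ be the total variation distance between its law at time $t$, given $T_n$, and the normalized area. For every $\varepsilon\in(0,1)$ we have $d_n((1-\varepsilon)\log n)\to1$ and $d_n((1+\varepsilon)\log n)\to0$ in probability.
\end{corollary}

The proof of Theorem \ref{thm:main} uses no trace formula. Theorem \ref{thm:iso} shows that an eigenfunction with eigenvalue below $1/4$ cannot concentrate on a small set. To treat spread out eigenfunctions, we cut $T_n$ along a spanning tree and show that what remains behaves like a configuration model, up to factors $e^{o(n)}$. This bounds the entropy of every random field on $T_n$. Certain Gaussian fields attain the bound. Adding a small multiple of a non-local eigenfunction to such a field would keep its entropy and lower the bound, which is impossible.

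The entropy bound is a relative form of Bowen's $f$-invariant \cite{Bow}, and the configuration model with prescribed neighbourhoods is that of Bordenave and Caputo \cite{BC}. Entropy has been applied to spectral questions before. Backhausz and Szegedy \cite{BS} used entropy and Gaussian perturbations to study eigenvectors of random regular graphs, and Austin \cite{Aus} gave an entropy proof of strong convergence for random unitary matrices. Passing from a one-ended forest to a dual tree is an idea from \cite{BLPS,CGMT}, and the encoding by parentheses goes back to Mullin \cite{Mul}.

Throughout, $c$ and $C$ are positive constants that may change between occurrences. We write $o_\delta(1)$ for a quantity that tends to $0$ with $\delta$.

\tableofcontents

\section{Background}

\subsection{Darts and local limits}\label{sec:darts}

A \textbf{dart} is a side of a triangle, oriented so that the triangle is on its left. A triangulation with $2n$ faces has $6n$ darts. It is described by two permutations of them: $\sigma$ sends a dart to the next side of its triangle, and $\alpha$ sends it to the side to which it is glued. The root dart is called $\rho$. Neighbourhoods are taken in the bounded degree graph that joins each dart $a$ to $\sigma a$ and $\alpha a$. When the limit has finite vertex degrees, this gives the usual local convergence.

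A \textbf{field} is a function on darts with values in a Polish space. The \textbf{empirical law} of a finite triangulation with a field is its law when rooted at a uniform dart. For deterministic $t_n$ and $F_n$, we write $(t_n,F_n)\to(\T,F)$ if the empirical laws converge weakly in the local topology. Such a limit is \textbf{unimodular}: its law is invariant under moving the root by $\sigma$ or $\alpha$, and so it satisfies the mass transport principle \cite{AL}.

A \textbf{factor} is a field of the form $a\mapsto\Phi(\T,a)$ with $\Phi$ measurable. Factors indexed by pairs or sets of darts are defined in the same way. We shall use the following facts without comment.
\begin{itemize}
\item If $(\T,F)$ is unimodular and $F$ is integrable, then $\bar F(a):=\E[F(a)\mid\T]$ is a factor.
\item If $t_n\to\T$ and $\Phi$ is a bounded factor with values in $\R^d$ or in a finite set, there are uniformly bounded fields $\Phi_n$ with $(t_n,\Phi_n)\to(\T,\Phi)$. To find them, approximate $\Phi$ by functions of finite neighbourhoods and use a diagonal argument. We call $\Phi_n$ a \textbf{model} of $\Phi$.
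\item A model of a factor converges jointly with any other convergent sequence of fields, since the factor is determined by $\T$.
\end{itemize}

\subsection{Enumeration of triangulations}

Let $\tau(m,\gamma)$ be the number of rooted triangulations with $2m$ faces and genus $\gamma$. The following estimates are from \cite[Lemma 26 and Theorem 3]{BL}; see \cite[Section 2.2]{BCL} for the uniformity. As $m\to\infty$,
\begin{align}
\tau(m-1,\gamma)/\tau(m,\gamma)&=\kappa(\gamma/m)+o(1),\label{eq:ratio}\\
\tau(m,\gamma)&=m^{2\gamma}\exp\big(\Upsilon(\gamma/m)m+o(m)\big).\label{eq:asym}
\end{align}
The first is uniform for $\gamma/m$ in compact subsets of $[0,1/2)$, and the second is uniform for $0\le\gamma\le(m+1)/2$. The function $\Upsilon$ is continuous and $\Upsilon(0)=\log(1/\kappa_c)$. By treating small and large values of $\gamma/m$ separately, \eqref{eq:asym} gives for each $\kappa'<\kappa_c$ a constant $C$ with
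\begin{equation}\label{eq:upper}
\tau(m,\gamma)\le C^{\gamma+1}m^{2\gamma}(\kappa')^{-m}\qquad\text{for all }m\ge1,\ \gamma\ge0 .
\end{equation}
Finally, the Goulden--Jackson recursion implies (see \cite[Section 2.2]{BCL})
\begin{equation}\label{eq:GJ}
\tau(m+2,\gamma)\ge m^2\,\tau(m,\gamma-1).
\end{equation}

\subsection{The PSHT}

We need a few standard properties of $\T$. They are usually stated for the loopless model, so we give proofs in Appendix \ref{sec:app}. Let $\deg$ denote the degree of the origin of $\rho$.

\begin{lem}\label{lem:psht}
\begin{enumerate}
\item[(i)] $\T$ is ergodic: events that do not depend on the root are trivial.
\item[(ii)] $\E[1/\deg]=(1-2\theta)/6$ and $\E[\deg]<\infty$.
\item[(iii)] Almost surely the unrooted map $\T$ has no non-trivial orientation preserving automorphism.
\end{enumerate}
\end{lem}

Ergodic unimodular laws are extremal \cite{AL}. A subsequential limit in distribution of the empirical law of $T_n$ is a random unimodular law whose mean is the law of $\T$. Hence the empirical law of $T_n$ converges in probability to the law of $\T$.

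\subsection{Hyperbolic surfaces}

The following facts are classical (see \cite{Bus,Cha}). Here $X$ is a closed hyperbolic surface.
\begin{enumerate}
\item[(H1)] Every compactly supported smooth $f$ on $\HH$ satisfies $\int|\nabla f|^2\ge\frac14\int f^2$.
\item[(H2)] (Cheng's inequality.) For fixed $k$, $\lambda_k(X)\le1/4+o(1)$ as the genus tends to infinity.
\item[(H3)] (Cheeger's inequality.) Let $f$ be smooth and $u=(|f|-M)_+$. If $\len(\partial A)\ge c\area(A)$ for all domains $A\subset\{u>0\}$, then $\int|\nabla u|^2\ge\frac{c^2}4\int u^2$.
\item[(H4)] Let $A\subsetneq X$ be a connected domain such that no component of $X\setminus A$ is a disc, and let $k=\max(-\chi(A),0)$. Then
\[
|\area(A)-2\pi k|\le\len(\partial A).
\]
If $k\ge1$, then $\pi_1(A)$ injects into $\pi_1(X)$, and the convex core of $\HH/\pi_1(A)$ has area $2\pi k$ and its interior embeds in $X$.
\item[(H5)] If $H$ is a non-cyclic subgroup of $\pi_1(X)$ generated by $k+1$ elements, the convex core of $\HH/H$ has area at most $2\pi k$.
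\end{enumerate}
For a disc, the inequality in (H4) is the isoperimetric inequality of $\HH$. In the other cases, straighten each boundary curve to a closed geodesic. In Fermi coordinates about that geodesic the area form is $d(\sinh r\,ds)$, and the form $\sinh r\,ds$ has norm less than $1$. So the signed area swept by the curve is at most its length.

\section{Entropy}

\subsection{Cutting along a forest}

Conley, Gaboriau, Marks and Tucker-Drob \cite{CGMT} proved the following. Let a locally finite measure preserving Borel graph on a standard probability space have infinite components, almost none of which is two-ended. Then it has a Borel spanning subforest, almost all of whose components are one-ended.

We apply this to the space of triangulations with a marked vertex, equipped with the law of $\T$ biased by $1/\deg$. By Lemma \ref{lem:psht}(iii), moving the marked vertex along edges defines such a graph, and its components are copies of the simple graph underlying $\T$. Choosing among parallel edges in a Borel way, we obtain a spanning forest of $\T$ which is a factor and has one-ended components. We fix it once and for all.

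Put $s(a)=0$ if the edge of the dart $a$ is not in the forest. Otherwise put $s(a)=-$ if $a$ points towards the end of its tree, and $s(a)=+$ if it points away from it.

Let $\mathbb S$ be the graph on the triangles of $\T$ formed by the duals of the edges outside the forest. It has no cycle, since a cycle would enclose a finite component of the forest. It is connected, since one can go from one side of a forest edge to the other by walking around the finite subtree that this edge cuts off. So $\mathbb S$ is a tree. Along the contour of the forest, the signs $+$ and $-$ behave as opening and closing parentheses, and $\alpha$ pairs the matching ones. Hence the plane tree $\mathbb S$ and the signs determine $\T$.

For $r\ge1$, let $B_r(a)$ be the set of darts whose triangle is within distance $r$ in $\mathbb S$ of the triangle of $a$. If $s(a)=0$, let $B'_r(a)=B_r(a)\cap B_r(\alpha a)$. For a factor $J(B)$ indexed by finite sets of darts, define
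\[
\cB_r[J(B)]=\E\Big[\tfrac13J(B_r(\rho))-\tfrac12\one_{\{s(\rho)=0\}}J(B'_r(\rho))\Big].
\]
We write $H$ for Shannon entropy, and $H_\T$ for the entropy of a conditional law given $\T$. The restriction of a field $Y$ to $B$ is denoted by $Y_B$.

\begin{defn}\label{def:typ}
Let $t_n$ be deterministic triangulations with $2n$ faces and genus $g_n$, with $n$ ranging over an infinite set. The sequence is \textbf{typical} if $t_n\to\T$ and the following holds. Let $Y_n$ be random fields on $t_n$ with values in a fixed finite set. Suppose that along a subsequence their empirical laws converge in probability to the law of some $(\T,Y)$. Then, along this subsequence and for every $r\ge1$,
\begin{equation}\label{eq:entropy}
\limsup\frac{H(Y_n)}{6n}\le\cB_r[H_\T(Y_B)].
\end{equation}
\end{defn}

\begin{prop}\label{prop:typ}
Define all the $T_n$ on one probability space. Every subsequence has a further subsequence along which $(T_n)$ is almost surely typical.
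\end{prop}

\subsection{Rewiring}

In this subsection we prove Proposition \ref{prop:typ}. Let $N=2n$ and $D=\{1,\dots,N\}\times\mathbb Z/3\mathbb Z$, with $\sigma(i,j)=(i,j+1)$. A \textbf{pattern} is a pair $G=(s,\beta)$, where $s:D\to\{0,+,-\}$ and $\beta$ is an involution of $D$ whose fixed points are exactly the darts with $s\ne0$. We think of it as $N$ triangles glued according to $\beta$. The unglued darts are called \textbf{legs}, and $M$ denotes the number of glued darts.

Take a triangulation on $D$ with a spanning tree. Cut along the tree, and give the sign $+$ to the darts of the tree that point away from a chosen vertex and the sign $-$ to the other darts of the tree. The result is a pattern, from which the triangulation is recovered by matching parentheses. If the genus is $g_n$, Euler's formula gives
\begin{equation}\label{eq:M}
M/2=N+2g_n-1 .
\end{equation}

The \textbf{view} $V_R(a)$ of a dart $a$ is the list of the values $s(wa)$, where $w$ ranges over words in $\sigma$ and $\beta$ that contain $\beta$ at most $R$ times. It takes finitely many values. Views are defined in $(\T,s)$ in the same way. The \textbf{colour} of a glued dart is $V'_R(a)=(V_{R-1}(a),V_{R-1}(\beta a))$, which is a function of $V_R(a)$. The \textbf{reverse} of a colour is obtained by exchanging its two entries. For a field $y$, we define $W_r$ and $W'_r$ like $V_r$ and $V'_r$, with $y$ in place of $s$.

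Two patterns are in the same \textbf{$R$-class} if they have the same function $V_R$ on $D$. The $R$-class of $(s,\beta)$ consists of all $(s,\beta')$ such that $\beta'$ pairs each glued dart with a dart of the reverse colour. This condition is clearly necessary. Conversely, it gives $V_{R-1}(\beta'a)=V_{R-1}(\beta a)$ for all $a$. A view of depth $j$ at $a$ is determined by the signs on the triangle of $a$ and the views of depth $j-1$ at the darts $\beta\sigma^ia$. So, by induction on $j\le R$, the two patterns have the same views.

Fix a finite set $\mathcal A$ and $1\le r\le R$. The \textbf{profile} of a field $y:D\to\mathcal A$ on a pattern is the law $\pi$ of $(V_R,W_r)$ at a uniform dart. There are polynomially many profiles. Put
\[
\Psi(\pi)=\tfrac13H_\pi(W_r\mid V_R)-\tfrac12\,\pi(s=0)\,H_{\pi(\cdot\mid s=0)}(W'_r\mid V'_R).
\]
A pattern is \textbf{$\varepsilon$-bad} if, for some $\pi$, it carries more than $\exp(6n\Psi(\pi)+\varepsilon n)$ fields of profile $\pi$.

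\begin{lem}\label{lem:class}
In every $R$-class, the proportion of $\varepsilon$-bad patterns is at most $n^Ce^{-\varepsilon n}$, where $C=C(\mathcal A,R)$.
\end{lem}

\begin{proof}
Suppose $M$ objects are coloured from a fixed finite set, and the empirical law of the colours has entropy $h$. By Stirling's formula, the number of perfect matchings that pair every colour with its reverse is either zero or
\begin{equation}\label{eq:match}
\exp\big(\tfrac M2(\log M-1-h)+O(\log n)\big).
\end{equation}
This gives the size of the class.

We now count pairs $(G,y)$ with $G$ in the class and profile $\pi$. We first choose the function $W_r$ on $D$, which determines $y$. It is specified by its values at one dart of each triangle. Give these values the product of the weights $\pi(W_r\mid V_R)$. The total weight of all choices is at most $1$. Passing from $a$ to $\sigma a$ acts bijectively on views and preserves $\pi$, so the weight of a triangle is the same at its three darts. Therefore each choice of profile $\pi$ has weight $\exp(-NH_\pi(W_r\mid V_R))$, and there are at most $\exp(NH_\pi(W_r\mid V_R))$ such choices.

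Next, $\beta$ must pair each value of $(V'_R,W'_r)$ with its reverse. We bound the number of such $\beta$ by \eqref{eq:match} and divide by the size of the class. The mean number of fields of profile $\pi$ is then at most $n^C\exp(6n\Psi(\pi))$. Markov's inequality and a union bound over $\pi$ finish the proof.
\end{proof}

The next lemma says that triangulations are not exponentially rare among the relevant patterns. Let $\cG(R,\eta)$ be the set of patterns that satisfy \eqref{eq:M} and in which the empirical law of $V_R$ is within total variation distance $\eta$ of the law of $V_R(\rho)$ in $(\T,s)$. It is a union of $R$-classes.

\begin{lem}\label{lem:size}
For every $\varepsilon>0$ there are $R_0$ and $\eta>0$ such that, for each $R\ge R_0$ and all large $n$,
\[
|\cG(R,\eta)|\le e^{\varepsilon n/2}\,N!\,3^N\tau(n,g_n).
\]
\end{lem}

\begin{proof}
We define the \textbf{closure} $\bar G$ of a pattern $G$ as follows. Along each boundary cycle, repeatedly glue a leg with sign $+$ to the next unglued leg whenever the latter has sign $-$. To each leg that remains, attach a new triangle whose other two sides are glued to each other. These operations are planar, so they preserve the genus of each component.

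Suppose $\bar G$ has $q$ components and total genus $g'$. Let $F\ge q$ be the number of cycles of $\sigma\beta$, which are the faces of the ribbon graph dual to $G$. Euler's formula reads $N-M/2+F=2q-2g'$. With \eqref{eq:M} it gives
\begin{equation}\label{eq:genus}
2g'=2g_n-1+2q-F\le2g_n+q .
\end{equation}

Let $\delta>0$ and $\eta=\delta$. Choose $k\ge1/\delta$ and a function $s^k$ of the neighbourhood of radius $k$ such that $\P(s^k(\T,\rho)\ne s(\rho))<\delta$. Call a possible value of $V_R(\rho)$ \emph{good} if the parentheses that are matched inside this view already determine the neighbourhood of radius $k$ of $\rho$, and if $s^k$ and $s$ agree at $\rho$. For all $R$ larger than some $R_0\ge k$, the view is good with probability at least $1-2\delta$.

Call a pattern \emph{tree-like} if, for all but $\delta n$ darts, the dual ball of radius $R$ has no cycle. For large $n$, at least half of each class is tree-like. Indeed, call a colour rare if it occurs fewer than $\sqrt n$ times. Only $O(\sqrt n)$ darts have a rare colour in their ball. When we explore a ball in a uniform pattern of the class, each dart whose colour is not rare closes a cycle with probability $O(n^{-1/2})$. Markov's inequality gives the claim.

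It is therefore enough to count tree-like $G\in\cG(R,\eta)$. In such a pattern, all but $O(\delta n)$ darts have a good view and a ball with no cycle. At such a dart, $s$ agrees with $s^k$ computed in $\bar G$, and no new triangle is attached. Also its cycle under $\sigma\beta$ has length at least $k$, because the faces of the infinite tree $\mathbb S$ are infinite. Hence $q\le F=O(\delta n)$, the closure has $2n'=2n+O(\delta n)$ faces, and $g'=g_n+O(\delta n)$.

Such a pattern is specified by the following data:
\begin{itemize}
\item an ordered list of the $q$ components of $\bar G$, each with a root;
\item the set of new triangles and the corrections that turn $s^k$ into $s$, for which there are $e^{o_\delta(1)n}$ choices;
\item the labelling of the other triangles, for which there are $N!\,3^N$ choices.
\end{itemize}
Each pattern arises from at least $q!$ such data. Two rooted cubic maps can be joined injectively: subdivide their root edges, connect the new vertices by a bridge, and root the result at the bridge. By duality, the number of ordered lists with given $q$, $n'$ and $g'$ is at most $\tau(n'+q-1,g')$. By \eqref{eq:asym} and \eqref{eq:genus}, for large $n$ this is at most $n^q\,\tau(n,g_n)\,e^{o_\delta(1)n}$. Finally $n^q/q!\le(en/q)^q\le e^{o_\delta(1)n}$. We sum over $q,n',g'$ and take $\delta$ small.
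\end{proof}

\begin{proof}[Proof of Proposition \ref{prop:typ}]
We first check that, if $t_n\to\T$, the factor $s$ has a model that comes from spanning trees of $t_n$. Model the forest by sets of edges. In $\T$, exactly one dart with sign $-$ leaves each vertex, so the number of edges in the model is the number of vertices plus $o(n)$. The model has $o(n)$ components, since the components of the forest are infinite. So it becomes a spanning tree after deleting and adding $o(n)$ edges, which does not affect the limit. Orient this tree away from any vertex. For fixed $j$ and large $n$, at most $j$ edges cut off a subtree that has at most $j$ vertices and contains that vertex. Hence the signs converge as well.

For each triangulation $t$ on $D$ of genus $g_n$, choose an oriented spanning tree for which the empirical law is as close as possible to that of $(\T,s)$, in a fixed metric for weak convergence. Let $G(t)$ be the resulting pattern. The map $t\mapsto G(t)$ is injective. With a uniform labelling, $T_n$ is uniform among the $N!\,3^N\tau(n,g_n)/6n$ such triangulations. So for $R\ge\max(R_0(\varepsilon),r)$, Lemmas \ref{lem:class} and \ref{lem:size} give
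\[
\P\big(G(T_n)\in\cG(R,\eta)\text{ and }G(T_n)\text{ is $\varepsilon$-bad}\big)\le n^Ce^{-\varepsilon n/2}.
\]
Pass to a subsequence along which $T_n\to\T$ almost surely. Then $G(T_n)\in\cG(R,\eta)$ eventually. By Borel--Cantelli, the following holds almost surely: for all $\mathcal A$, all $r$, all rational $\varepsilon>0$ and all large $R$, the pattern $G(T_n)$ is eventually not $\varepsilon$-bad.

Fix such a realization, and let $Y_n$ be as in Definition \ref{def:typ}. The profile of $Y_n$ converges in probability to the law $\pi_R$ of $(V_R(\rho),W_r(\rho))$ in $(\T,s,Y)$. Since $\Psi$ is continuous, with probability tending to one $Y_n$ lies in a set of at most $\exp(6n\Psi(\pi_R)+2\varepsilon n)$ fields. Hence $\limsup H(Y_n)/6n\le\Psi(\pi_R)+\varepsilon$. The views of all depths determine $\T$, so $\Psi(\pi_R)\to\cB_r[H_\T(Y_B)]$ as $R\to\infty$, by martingale convergence. Letting $\varepsilon\to0$ proves \eqref{eq:entropy}.
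\end{proof}

\subsection{Gaussian fields}

We now turn \eqref{eq:entropy} into a statement about quadratic forms. Operators on $\R^d$-valued fields are viewed as matrices indexed by darts, with $d\times d$ blocks as entries.

\begin{prop}\label{prop:gauss}
Let $(t_n)$ be typical, and let $F_n$ be uniformly bounded $\R^d$-valued fields with $(t_n,F_n)\to(\T,F)$. Put $h=F-\bar F$. Let $P$ be a symmetric matrix which is a factor of $\T$, with entries and range bounded by a constant. If $P$ is almost surely positive semidefinite on $\ell^2$, then
\[
\E\big[h(\rho)\cdot(Ph)(\rho)\big]\ge0 .
\]
\end{prop}

\begin{proof}
Let $Z_r$ be the set of darts $a$ such that all darts within the range of $P$ from $a$ lie in $B_r(a)$. Since $\mathbb S$ is connected, $Z_r$ increases to the set of all darts. By dominated convergence we may replace $P$ by $\one_{Z_r}P\one_{Z_r}+\delta I$. So we assume that $\delta I\le P\le KI$ and that $P(a,b)=0$ unless $b\in B_r(a)$. Let $\Sigma=P^{-1}$, and let $\Sigma_B$ be its restriction to $B\times B$. The inverse $\Sigma_B^{-1}$ is extended by zeros to a matrix on all darts.

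\medskip\noindent\emph{Step 1: three identities.} The set $B_r(a)$ depends only on the vertex $x$ of $\mathbb S$ containing $a$, and $B'_r(a)$ only on the edge $e$ of $\mathbb S$ crossing $a$. Call these sets $B(x)$ and $B'(e)$. We claim that
\begin{equation}\label{eq:junction}
P=\sum_x\Sigma_{B(x)}^{-1}-\sum_e\Sigma_{B'(e)}^{-1}.
\end{equation}
Each entry of the right side is a finite sum. Fix a dart $a$ and root $\mathbb S$ at its triangle $x_0$. Let $x\ne x_0$, let $e$ be the edge from $x$ to its parent, and write $B'=B'(e)$. Outside $B'$, the matrix $P$ has no entry between the two sides of $e$. By the Schur complement formula,
\[
\Sigma(b,a)=\Sigma_{b,B'}\,\Sigma_{B'}^{-1}\,\Sigma_{B',a}
\]
for every $b$ in $B'$ or on the side of $x$, and in particular for $b\in B(x)$. This says that $\Sigma_{B(x)}^{-1}$ and $\Sigma_{B'}^{-1}$ agree on the column $\Sigma(\cdot,a)$. So when the right side of \eqref{eq:junction} is applied to this column, only the term $x_0$ survives, and it gives the column of the identity matrix at $a$. This proves \eqref{eq:junction}.

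By mass transport, for any matrix $L$ which is a factor with bounded entries,
\begin{equation}\label{eq:traces}
\cB_r[\Tr(\Sigma_B^{-1}L_B)]=\E\Tr(PL)(\rho,\rho),\qquad \cB_r[\Tr L_B]=\E\Tr L(\rho,\rho).
\end{equation}
The second identity is the case $P=I$ of the first. We also have
\begin{equation}\label{eq:logdet}
\cB_r[\log\det\Sigma_B]=\E\Tr(\log\Sigma)(\rho,\rho).
\end{equation}
To see this, replace $P$ by $P+zI$ with $z\ge0$. By \eqref{eq:traces} with $L=\Sigma^2$, both sides have derivative $-\E\Tr\Sigma(\rho,\rho)$ in $z$. Both are $-d\log z+o(1)$ as $z\to\infty$.

\medskip\noindent\emph{Step 2: a random field on $t_n$.} Let $P_n$ be a symmetric model of $P$ with bounded entries and range. Let $h_n$ be $F_n$ minus a model of $\bar F$. Let $\varphi$ be the continuous function that equals $1/x$ on $[\delta,K]$ and is constant on each side of this interval, and put $\Sigma_n=\varphi(P_n)$. For $0<u<1$ and a standard Gaussian vector $\xi$, define
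\[
Y_n=\Sigma_n^{1/2}\xi+uh_n .
\]
The empirical law of $Y_n$ converges in probability to that of $Y=Z+uh$, where, given $(\T,h)$, the field $Z$ is centred Gaussian with covariance $\Sigma$. Indeed, if $\sqrt\varphi$ is replaced by a polynomial, the field has bounded range of dependence and Chebyshev's inequality applies. The replacement makes a uniformly small error in mean square.

Write $\KL$ for relative entropy with respect to the standard Gaussian measure, and $\KL_\T$ for the same quantity for a conditional law given $\T$. We have $2\KL(Y_n)=\Tr(\Sigma_n-I-\log\Sigma_n)+u^2|h_n|^2$. By polynomial approximation again,
\[
\frac{\KL(Y_n)}{6n}\longrightarrow\ell:=\tfrac12\,\E\big[\Tr(\Sigma-I-\log\Sigma)(\rho,\rho)+u^2|h(\rho)|^2\big].
\]
Split $\R$ into $2^j$ intervals of equal Gaussian measure, and record only the interval that contains each coordinate. This can only decrease relative entropy. The relative entropy of the discretized field on a set $B$ is $|B|\,dj\log2$ minus its Shannon entropy, and $\cB_r[|B|]=1$. So \eqref{eq:entropy} bounds $\ell$ from below by $\cB_r$ of the relative entropies of the discretized $Y_B$. As $j\to\infty$ these increase to $\KL_\T(Y_B)$, which is bounded. We conclude that
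\begin{equation}\label{eq:KL}
\ell\ge\cB_r[\KL_\T(Y_B)].
\end{equation}

\medskip\noindent\emph{Step 3: expansion in $u$.} Condition on $\T$. The field $h$ is then centred; let $\Gamma$ be its covariance matrix. Writing out the density of $Z_B$ gives
\[
\KL_\T(Y_B)=\tfrac12\Tr\big(\Sigma_B-I-\log\Sigma_B+u^2\Gamma_B-u^2\Sigma_B^{-1}\Gamma_B\big)+\mathcal R_B ,
\]
where $\mathcal R_B\ge0$ is the relative entropy of $Y_B$ with respect to $Z_B$. It is at most the corresponding chi-square divergence. With $h'$ an independent copy of $h$ given $\T$, this gives
\[
\mathcal R_B\le\E\big[\exp(u^2h_B\cdot\Sigma_B^{-1}h'_B)\mid\T\big]-1=O(u^4),
\]
uniformly in $\T$, because $h$ is bounded and centred. By \eqref{eq:traces} and \eqref{eq:logdet},
\[
\cB_r[\KL_\T(Y_B)]=\ell-\tfrac{u^2}2\,\E[h(\rho)\cdot(Ph)(\rho)]+O(u^4).
\]
We compare this with \eqref{eq:KL} and let $u\to0$.
\end{proof}

\section{Geometry}

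From now on $(t_n)$ is a typical sequence. When working with it, we also write $X_n$ for $X(t_n)$.

\subsection{The hyperbolic metric}

Let $\Delta$ be the unit equilateral triangle, and let $\iota_a$ identify $\Delta$ with the triangle of the dart $a$. The \textbf{core} $\Delta^\circ$ is $\Delta$ minus the open discs of Euclidean radius $1/4$ about its corners. In any triangulation, the complement of the cores is a disjoint union of discs, one around each vertex.

Let $m_a\in L^1(\Delta)$ be the density of hyperbolic area, pulled back by $\iota_a$. If we remove the vertices from $X(t)$, then by Schwarz reflection every face is an ideal triangle for the hyperbolic metric of the punctured surface. So the Schwarz lemma gives
\begin{equation}\label{eq:schwarz}
m_a\le m_*,\qquad\int_\Delta m_*=\pi,
\end{equation}
for a fixed function $m_*$ that is continuous away from the corners. In particular, all cores have hyperbolic diameter at most a universal constant $c_0$.

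\begin{lem}\label{lem:metric}
Almost surely $X(\T)$ is conformally a disc, and $(t_n,m)\to(\T,m)$.
\end{lem}

\begin{proof}
Let $U_R$ be the union of the open stars of the vertices within graph distance $R$ of the origin of $a$. Let $m^R_a$ be the area density of the hyperbolic metric of $U_R$ on the triangle of $a$. On $t_n$, the Schwarz lemma gives $m_a\le m_a^R$. On $\T$, as $R\to\infty$, $m^R_a$ decreases to $m_a$ if $X(\T)$ is a disc, and to $0$ if it is the plane. For $R\ge2$ the integrals $\int m_a^R$ are bounded by a universal constant, by the Schwarz lemma applied to the cones of Euclidean radius $3/4$ about the three corners, which are immersed in $U_R$.

On $t_n$ the average of $\int m_a$ is $4\pi(g_n-1)/2n\to2\pi\theta>0$. So $X(\T)$ is a disc with positive probability, and by ergodicity almost surely. It remains to prove that
\begin{equation}\label{eq:GB}
\E\int_\Delta m_\rho=2\pi\theta .
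\end{equation}
Indeed, the average of $\|m^R_a-m_a\|_1$ over $t_n$ then tends to $0$ as $n\to\infty$ and then $R\to\infty$.

We use the Gauss--Bonnet formula and mass transport, as in \cite{AHNR}. Let $\Theta(a)$ be the total geodesic curvature of the dart $a$, so that $\Theta(\alpha a)=-\Theta(a)$. At a vertex of degree $d$, consecutive edges meet at angle $2\pi/d$. So the area of a triangle is $\pi-\sum2\pi/d+\sum\Theta$, where the sums are over its corners and its sides. If $\Theta(\rho)$ is integrable then it has mean zero, and \eqref{eq:GB} follows from Lemma \ref{lem:psht}(ii).

Take an embedded disc in $X(\T)$ with a conformal coordinate $|\zeta|<1$, and write the metric as $\varrho\,|d\zeta|$. The uniformizing map is univalent on this disc. The Koebe distortion theorem and the Schwarz--Pick lemma give $|\nabla\log\varrho|\le8/(1-|\zeta|^2)$. The total geodesic curvature of a straight segment in this coordinate is the integral of the normal derivative of $\log\varrho$.

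At a vertex of degree $d$ we use $\zeta=(4z)^{6/d}$, where $z$ is the flat coordinate. The part of an edge with $|z|\le1/8$ is then a radial segment with $|\zeta|\le2^{-6/d}$, and it contributes at most $C\log(2d)$. The rest of the edge is covered by the central halves of a bounded number of embedded flat discs, and it contributes $O(1)$. So $\Theta(\rho)$ is integrable by Lemma \ref{lem:psht}(ii).
\end{proof}

\subsection{Functions on the surface}

We identify a function $f$ on $X(t)$ with the $L^2(\Delta)$-valued field $f_a=f\circ\iota_a$. On $X_n$, put
\[
\cE_n(f)=\frac1{2n}\int|\nabla f|^2\,dA,\qquad\cM_n(f)=\frac1{2n}\int f^2\,dA,\qquad Q_n=\cE_n-\tfrac14\cM_n .
\]
Energy is conformally invariant, so it can be computed in the flat metric.

An \textbf{invariant function} is a random $f\in H^1_{\rm loc}(X(\T))$ such that $(\T,f)$ is unimodular and $\|f\|^2:=\cE(f)+\cM(f)<\infty$, with $\cE$ and $\cM$ as in \eqref{eq:forms}. Thus $\cH$ consists of the invariant functions that are factors. Put $Q=\cE-\frac14\cM$. The Poincar\'e inequality and \eqref{eq:schwarz} give
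\begin{equation}\label{eq:poinc}
\|f_a\|^2_{H^1(\Delta)}\le C\Big(\int_{\Delta^\circ}m_a\Big)^{-1}\int_\Delta\big(|\nabla f_a|^2+f_a^2\,m_a\big).
\end{equation}
So $\bar f=\E[f\mid\T]$ is a well defined element of $\cH$. The difference $f-\bar f$ is orthogonal to $\cH$ for both $\cE$ and $\cM$.

To apply Proposition \ref{prop:gauss} we discretize. Let $\Diamond$ be the open rhombus made of two unit triangles. Let $j_a:\Diamond\to X(t)$ be the flat local isometry that takes the short diagonal to the dart $a$. We write $j_{a*}$ for the push-forward of functions, obtained by summing over preimages. Given $e_1,\dots,e_d\in C_c^\infty(\Diamond)$, an $\R^d$-valued field $F$ defines the function
\[
\mathcal IF=\sum_a\sum_{i\le d}F_i(a)\,j_{a*}e_i .
\]

\begin{lem}\label{lem:approx}
Let $f$ be a bounded invariant function and $\delta>0$. There are $d$ and $e_i,e_i^*\in C_c^\infty(\Diamond)$ such that the field $F_i(a)=\int_\Diamond(f\circ j_a)\,e_i^*$ satisfies $\|f-\mathcal IF\|<\delta$.
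\end{lem}

\begin{proof}
Let $\omega$ be a smooth function of the Euclidean distance to the nearest vertex, with values in $[0,1]$, which vanishes near the vertices and equals $1$ outside small discs around them. Points have zero capacity, so we can make $\int_\Delta|\nabla\omega|^2$ as small as we like. Since $f$ is bounded, we can arrange that $\|f-\omega f\|<\delta/2$.

Take a non-negative $\vartheta_0\in C_c^\infty(\Diamond)$ that is positive on a large compact set. Then $\sum_aj_{a*}\vartheta_0$ is the same function on every triangle, and it is positive on the support of $\omega$. Dividing $\omega\vartheta_0$ by it, we obtain $\vartheta\in C_c^\infty(\Diamond)$ with $\sum_aj_{a*}\vartheta=\omega$. Hence
\[
\omega f=\sum_aj_{a*}\big(\vartheta\cdot f\circ j_a\big).
\]
Let $O$ be a relatively compact open subset of $\Diamond$ that contains the support of $\vartheta$. Let $e_i\in C_c^\infty(O)$ be an orthonormal basis of $H^1_0(O)$ for the Dirichlet inner product. The coefficients of $\vartheta\cdot f\circ j_a$ in this basis are the $F_i(a)$, with $e_i^*=-\vartheta\,\nabla^2e_i$. By dominated convergence, $\|\omega f-\mathcal IF\|\to0$ as $d\to\infty$.
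\end{proof}

\begin{lem}\label{lem:centred}
\begin{enumerate}
\item[(i)] If the functions $f_n$ are uniformly bounded, $\cE_n(f_n)$ is bounded and $(t_n,f_n)\to(\T,f)$, then $Q(f-\bar f)\ge0$.
\item[(ii)] If $S_n$ is a set of triangles of $t_n$ with $o(n)$ boundary edges, then every limit point of $|S_n|/2n$ is $0$ or $1$.
\end{enumerate}
\end{lem}

\begin{proof}
Fix $e_1,\dots,e_d$. On finitely supported fields on $\T$, consider the quadratic form
\[
G\longmapsto\int|\nabla\mathcal IG|^2\,dA-\frac14\int(\mathcal IG)^2\,dA .
\]
Its matrix $P$ is a factor of bounded range, and its entries are bounded by \eqref{eq:schwarz}. It is positive semidefinite by (H1) and Lemma \ref{lem:metric}. For a bounded unimodular field $h$, mass transport gives $Q(\mathcal Ih)=3\,\E[h(\rho)\cdot(Ph)(\rho)]$. So Proposition \ref{prop:gauss} shows that
\begin{equation}\label{eq:QI}
Q\big(\mathcal I(F-\bar F)\big)\ge0
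\end{equation}
whenever $F$ is a limit of uniformly bounded fields on $t_n$.

For (i), note that $\cE(f)<\infty$ by lower semicontinuity. Apply Lemma \ref{lem:approx} to $f-\bar f$. The coefficients $\int(f_n\circ j_a)e_i^*$ converge to those of $f$, and they are linear in the function. So \eqref{eq:QI} shows that $Q\ge0$ at a function within $\delta$ of $f-\bar f$. Now let $\delta\to0$.

For (ii), suppose that $|S_n|/2n\to p$. Along a subsequence, the indicator of $S_n$ converges to a field that is almost surely constant, equal to $0$ or $1$. By ergodicity its conditional mean given $\T$ is $p$. Lemma \ref{lem:approx}, applied to the function $1$, gives a constant field $G$ with $Q(\mathcal IG)<0$. Applying \eqref{eq:QI} to $\one_{S_n}G$ gives $p(1-p)\,Q(\mathcal IG)\ge0$. So $p\in\{0,1\}$.
\end{proof}

\subsection{Small subcomplexes}

A \textbf{piece} of a finite triangulation $t$ is a connected union $K$ of closed triangles such that $X(t)\setminus K$ is non-empty and connected. It may be pinched at vertices. Its \textbf{perimeter} is the number of edges that have a triangle of $K$ on exactly one side. The next lemma is a first moment bound in the spirit of \cite{Mir,BCL}.

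\begin{lem}\label{lem:pieces}
There are $\varepsilon_0,c_1>0$ such that the following holds with probability tending to one. Every piece $K$ of $T_n$ with $v\le\varepsilon_0n$ triangles and $\chi(K)=-k\le-1$ has perimeter
\[
p\ge c_1\big(v+k\log(n/k)\big).
\]
\end{lem}

\begin{proof}
Glue the triangles outside $K$ along their common edges. This gives a connected surface with, say, $b$ boundary cycles, of total length $p$. Coning off these cycles gives a closed triangulation with $2n_2=2n-v+p$ faces. Replacing the complement of $K$ by $b$ cones gives a closed triangulation with $2n_1=v+p$ faces; let $\gamma$ be its genus. Then $k=2\gamma+b-2$, and the first triangulation has genus $g_n-j$, where $j=\gamma+b-1$. Note that $b\le p\le3v$, $k\le3v$ and $\gamma\le n_1\le2v$.

Up to the root, the pair $(T_n,K)$ is recovered from these two triangulations, each with $b$ marked darts, the first of which serves as its root. So the expected number of pieces with given $v,p,b,\gamma$ is at most
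\[
6n\,(6n_1)^{b-1}\tau(n_1,\gamma)\,(6n_2)^{b-1}\,\frac{\tau(n_2,g_n-j)}{\tau(n,g_n)} .
\]
Fix $\kappa(\theta)<\kappa_1<\kappa_2<\kappa_c$. We have $n_2+2j=n-n_1+p+2j$. If $\varepsilon_0$ is small and $n$ is large, \eqref{eq:GJ} and \eqref{eq:ratio} give
\[
\tau(n_2,g_n-j)\le n_2^{-2j}\,\tau(n_2+2j,g_n)\le n^{-2j}\,C^{p+j}\,\kappa_1^{n_1}\,\tau(n,g_n).
\]
We bound $\tau(n_1,\gamma)$ by \eqref{eq:upper} with $\kappa'=\kappa_2$. The expectation is then at most
\[
C^{p+\gamma}\,n_1\Big(\frac{\kappa_1}{\kappa_2}\Big)^{n_1}\Big(\frac{n_1}n\Big)^k\le C^p\,e^{-cv}\Big(\frac{Ck}n\Big)^k .
\]
Here we used $n_1\ge v/2$, $\gamma\le k$ and $x^ke^{-cx}\le(Ck)^k$. The constants remain valid if $\varepsilon_0$ is decreased.

If $p<c_1(v+k\log(n/k))$ with $c_1$ small, the last bound is at most $e^{-cv/2}(C\sqrt{k/n})^k$. For given $v$ and $k$ there are at most $3v(k+1)$ choices of $p,b,\gamma$. Take $\varepsilon_0$ with $C\sqrt{3\varepsilon_0}\le1/2$. The sum over $v$ and over $1\le k\le3\varepsilon_0n$ then tends to $0$.
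\end{proof}

We now add the conclusion of Lemma \ref{lem:pieces}, for all large $n$, to the definition of a typical sequence. Proposition \ref{prop:typ} remains true.

\subsection{Isoperimetry}

\begin{prop}\label{prop:iso}
Let $(t_n)$ be typical, and let $A_n\subset X_n$ be domains of area $o(n)$. Then $\liminf\len(\partial A_n)/\area(A_n)\ge1$.
\end{prop}

\begin{proof}
Suppose that $\len(\partial A)\le(1-\delta)\area(A)$ along a subsequence, where $A=A_n$. Passing to a component, we may assume that $A$ is connected. We add to $A$ all components of its complement that are discs. This decreases the ratio and at most doubles the area. By (H4), $k=-\chi(A)$ satisfies
\begin{equation}\label{eq:k}
\delta\area(A)\le2\pi k\le2\area(A).
\end{equation}
So $1\le k=o(n)$. The boundary of $A$ has at most $k+2$ components and length $O(k)$. Hence every neighbourhood of $A$ of bounded radius has area $O(k)$.

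\medskip\noindent\emph{A function on the triangles.} Let $u$ equal $1$ within distance $c_0$ of $A$, equal $0$ beyond distance $c_0+1$, and be linear in the distance in between. Then $\int|\nabla u|^2=O(k)$. For a triangle $x$, let $\hat u(x)$ be the Euclidean mean of $u$ over its core. The Poincar\'e inequality on two adjacent cores gives
\begin{equation}\label{eq:energy}
\sum_{x\sim y}\big(\hat u(x)-\hat u(y)\big)^2\le Ck ,
\end{equation}
where the sum is over the edges of the dual graph.

The cores of the triangles with $\hat u>0$ have total area $O(k)=o(n)$. By Lemma \ref{lem:metric}, the area of a uniformly chosen core converges in law to a positive variable. So there are $o(n)$ such triangles. By Lemma \ref{lem:centred}(ii), applied to unions of components, the complement of their union has a component $O$ with $2n-o(n)$ triangles.

\medskip\noindent\emph{Its level sets carry the topology of $A$.} Let $K_*$ be the union of the closed triangles whose cores meet $A$. On these triangles $\hat u=1$. Whenever a path in $A$ crosses the disc around a vertex, we can replace the crossing by two radii, and these lie in $K_*$. So $K_*$ is connected, and the image of $\pi_1(K_*)$ in $\pi_1(X_n)$ contains $\pi_1(A)$.

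For $z\in(0,1)$, take the union of the closed triangles with $\hat u>z$, and let $K_z$ be its component that contains $K_*$. Let $v(z)$ be the number of triangles of $K_z$ and $p(z)$ its perimeter. Let $K_z^+$ be the union of $K_z$ and all components of its complement other than the one containing $O$. This is a piece with $o(n)$ triangles and perimeter at most $p(z)$.

Write $\chi(K_z^+)=-k'$. The image $H$ of $\pi_1(K_z^+)$ in $\pi_1(X_n)$ is generated by $k'+1$ elements, and it contains $\pi_1(A)$. The interior of the convex core of $\HH/\pi_1(A)$ embeds in $X_n$, and therefore also in the convex core of $\HH/H$. By (H4) and (H5), $k\le k'$. Since $k'=o(n)$, Lemma \ref{lem:pieces} gives
\begin{equation}\label{eq:pz}
p(z)\ge c_1\big(v(z)+k\log(n/k)\big)\qquad\text{for all }z\in(0,1).
\end{equation}

\medskip\noindent\emph{The contradiction.} Let $U(x)=\sup\{z:x\subset K_z\}$, with $\sup\emptyset=0$. We have $U\le\hat u$, and $U(y)\ge\min(U(x),\hat u(y))$ when $x\sim y$. So $|U(x)-U(y)|\le|\hat u(x)-\hat u(y)|$. Put $J=\int_0^12z\,p(z)\,dz$. By \eqref{eq:pz},
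\[
\sum_xU(x)^2=\int_0^12z\,v(z)\,dz\le J/c_1 .
\]
By the Cauchy--Schwarz inequality and \eqref{eq:energy},
\[
J=\sum_{x\sim y}|U(x)^2-U(y)^2|\le(Ck)^{1/2}\,(6J/c_1)^{1/2}.
\]
So $J=O(k)$. But \eqref{eq:pz} also gives $J\ge c_1k\log(n/k)$, and $n/k\to\infty$.
\end{proof}

\begin{proof}[Proof of Theorem \ref{thm:iso}]
Suppose the theorem fails for some $\delta$. Then there are $\varepsilon_n\to0$ and a subsequence along which the following event has positive probability: some domain of area at most $\varepsilon_nn$ violates the inequality. We must make sure that this probability cannot tend to $0$ too slowly for a single $\varepsilon$ to work, and so we argue with deterministic sequences.

The conditions used to prove typicality are countably many events, each of probability tending to one: the empirical law is close to that of $\T$, the pattern is not bad, and Lemma \ref{lem:pieces} holds. By a diagonal argument there are sets $\Omega_n$ of labelled triangulations with $\P(T_n\in\Omega_n)\to1$, such that every sequence $t_n\in\Omega_n$ is typical. If no $\varepsilon$ works, then for every $i$ there are arbitrarily large $n$ and $t_n\in\Omega_n$ with a violating domain of area at most $n/i$. This produces a typical sequence that contradicts Proposition \ref{prop:iso}.
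\end{proof}

\section{Spectrum}

In this section we prove Theorems \ref{thm:main} and \ref{thm:ident} and Corollary \ref{cor:cutoff}. We continue to work with a typical sequence $(t_n)$.

A \textbf{test function} is a function $\psi=\mathcal I\Phi\in\cH$, for any choice of $e_1,\dots,e_d$, where $\Phi(a)$ depends only on a neighbourhood of $a$ of bounded radius. The same rule defines a function $\psi_n$ on $X_n$. Test functions form a vector space. It is dense in $\cH$, by truncation, Lemma \ref{lem:approx}, and approximation of factors by local rules. By Lemma \ref{lem:metric},
\begin{equation}\label{eq:test}
\cE_n(\psi_n)\to\cE(\psi),\qquad\cM_n(\psi_n)\to\cM(\psi).
\end{equation}

The following lemma combines the two previous sections.

\begin{lem}\label{lem:lsc}
Let $f_n$ be smooth functions on $X_n$ with $\cE_n(f_n)+\cM_n(f_n)$ bounded. Along a subsequence, $(t_n,f_n)\to(\T,f)$ for an invariant function $f$, and the following hold.
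\begin{enumerate}
\item[(i)] $\cM(f)\le\liminf\cM_n(f_n)$. For every test function $\psi$, we have $\cE_n(f_n,\psi_n)\to\cE(\bar f,\psi)$ and $\cM_n(f_n,\psi_n)\to\cM(\bar f,\psi)$.
\item[(ii)] $\liminf Q_n(f_n)\ge Q(\bar f)$.
\end{enumerate}
\end{lem}

\begin{proof}
By \eqref{eq:poinc} and Lemma \ref{lem:metric}, the $H^1(\Delta)$ norm of $f_n$ on a uniform triangle is tight. Rellich's theorem gives a convergent subsequence. Both $\cE$ and $\cM$ are lower semicontinuous along it. The contribution of one triangle to $\cE_n(f_n,\psi_n)$ or $\cM_n(f_n,\psi_n)$ is continuous for $L^2(\Delta)$ convergence on bounded sets of $H^1(\Delta)$, and its second moment is bounded. This proves (i).

For (ii), let $f^M=\max(-M,\min(f,M))$ and $u_n=(|f_n|-M)_+$. Then
\[
Q_n(f_n)=Q_n(f_n^M)+Q_n(u_n)-\frac M2\cdot\frac1{2n}\int u_n\,dA .
\]
We let $n\to\infty$ and then $M\to\infty$.

Since $\cM_n(f_n)$ is bounded, the subtracted term converges to $\frac M2\,\E\int_{\Delta_\rho}(|f|-M)_+\,dA$. This tends to $0$ as $M\to\infty$, because $\cM(f)<\infty$.

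The set $\{u_n>0\}$ has area at most $Cn/M^2$. So Proposition \ref{prop:iso} and (H3) give $\liminf_M\liminf_nQ_n(u_n)\ge0$.

Finally, $\cM_n(f_n^M)\to\cM(f^M)$ by Lemma \ref{lem:metric} and \eqref{eq:schwarz}. Lemma \ref{lem:centred}(i) then gives
\[
\liminf_nQ_n(f_n^M)\ge Q(f^M)=Q\big(\overline{f^M}\big)+Q\big(f^M-\overline{f^M}\big)\ge Q\big(\overline{f^M}\big).
\]
The right side tends to $Q(\bar f)$, because $\|\overline{f^M}-\bar f\|\le\|f^M-f\|\to0$.
\end{proof}

\begin{lem}\label{lem:eigen}
Let $f_n$ be eigenfunctions of $X_n$ with $\cM_n(f_n)=1$, whose eigenvalues converge to $\lambda<1/4$. Then the limit $f$ in Lemma \ref{lem:lsc} lies in $\cH$, and it satisfies $\cM(f)=1$ and $\cE(f,\cdot)=\lambda\cM(f,\cdot)$ on $\cH$. For every test function $\psi$,
\begin{equation}\label{eq:strong}
\cM_n(f_n-\psi_n)\to\cM(f-\psi).
\end{equation}
\end{lem}

\begin{proof}
By Lemma \ref{lem:lsc}(i), $\cE(\bar f,\psi)=\lambda\cM(\bar f,\psi)$ for all test functions $\psi$, and so for all $\psi\in\cH$. Lemma \ref{lem:lsc}(ii) now gives
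\[
\lambda-\tfrac14\ge Q(\bar f)=\big(\lambda-\tfrac14\big)\cM(\bar f).
\]
Since $\lambda<1/4$, we get $\cM(\bar f)\ge1\ge\cM(f)=\cM(\bar f)+\cM(f-\bar f)$. So $f=\bar f$ and $\cM(f)=1$. Expanding the square gives \eqref{eq:strong}.
\end{proof}

\begin{proof}[Proof of Theorems \ref{thm:main} and \ref{thm:ident}]
Put $\Lambda_k=\min(\mu_k,1/4)$. By Proposition \ref{prop:typ}, it is enough to argue along a typical sequence.

The density of test functions, \eqref{eq:test} and the min-max principle give $\limsup\lambda_k(X_n)\le\mu_k$. With (H2), this shows that $\limsup\lambda_k(X_n)\le\Lambda_k$.

Conversely, suppose that $\lambda_k(X_n)\to\lambda<1/4$ along a subsequence. Apply Lemma \ref{lem:eigen} to the first $k+1$ eigenfunctions, along a further subsequence. By \eqref{eq:test}, \eqref{eq:strong} and density, their limits are orthonormal for $\cM$. They are eigenfunctions in $\cH$ with eigenvalues at most $\lambda$, so $\mu_k\le\lambda$. Hence $\lambda_k(X_n)\to\Lambda_k$.

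If $\Lambda_1$ were $0$, this argument would give two orthonormal elements of $\cH$ with zero energy. Such a function is constant on $X(\T)$, and the constant is deterministic by ergodicity. So $\Lambda_1>0$.

Now suppose that $\Lambda_k<\lambda$ for all $k$, where $\lambda<1/4$. Then there are $k_n\to\infty$ with $\lambda_{k_n}(X_n)\le\lambda$. Let $\psi^1,\psi^2,\dots$ be test functions that are dense in $\cH$. In the span of the first $k_n+1$ eigenfunctions, choose $f_n$ with $\cM_n(f_n)=1$ that is orthogonal to $\psi^1_n,\dots,\psi^{k_n}_n$ for $\cM_n$. Lemma \ref{lem:lsc}(i) gives $\bar f=0$, and so $\liminf Q_n(f_n)\ge0$ along the subsequence by (ii). But $Q_n(f_n)\le\lambda-1/4<0$. This contradiction proves that $\Lambda_k\to1/4$.

Finally, take any sequence of normalized eigenfunctions with eigenvalues at most $1/4-\varepsilon$. By \eqref{eq:strong} and density, along a subsequence they are eventually within $\varepsilon$ of $\psi_n$ for a fixed test function $\psi$. The function $\psi_n$ is $R_n$-local for large $n$. This proves the last assertion of Theorem \ref{thm:ident}.
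\end{proof}

\begin{proof}[Proof of Corollary \ref{cor:cutoff}]
We follow the approach of Golubev and Kamber \cite{GK}. Lifted to $\HH$, the motion is at distance $r=(1+o(1))t$ from its starting point at time $t$, with high probability, and its direction is uniform and independent of $r$. By \eqref{eq:schwarz} and Lemma \ref{lem:metric}, the distance from the starting point to the centre of the root triangle is tight. A ball of radius $r$ has area at most $\pi e^r$. This gives the first claim.

Let $u$ be the initial density. The norm $\|u\|_2$ is tight, by Lemma \ref{lem:metric}. Given $r$, the position has density $A_ru$, where $A_r$ is the operator of averaging over circles of radius $r$. On eigenfunctions with eigenvalue at least $s(1-s)$, where $s\in[0,1/2]$, it acts by a factor of modulus at most $C(1+r)e^{-sr}$.

Choose $s<1/2$ with $(1+\varepsilon/2)s>1/2$, and then $k$ with $\Lambda_k>s(1-s)$. Let $\phi_j$ be orthonormal eigenfunctions. By Theorem \ref{thm:main}, with probability tending to one,
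\[
\Big\|A_ru-\frac1{\area(X_n)}\Big\|_1\le C\sqrt n\,(1+r)\Big(e^{-cr}\sum_{1\le j<k}|\langle u,\phi_j\rangle|+e^{-sr}\|u\|_2\Big).
\]
The root triangle is uniform given the unrooted map, so the integral of $\phi_j^2$ over it has mean $1/2n$. Hence $\sqrt n\,\langle u,\phi_j\rangle$ is tight. The right side therefore tends to $0$ in probability, uniformly over $r\ge(1+\varepsilon/2)\log n$.
\end{proof}

\section{Conclusion}\label{sec:open}

\subsection{The exceptional eigenvalues}

Theorem \ref{thm:ident} shows that $\lambda_1(X_n)\to1/4$ if and only if $\cE(f)\ge\frac14\cM(f)$ for all $f\in\cH$ of mean zero. This is an analogue of Selberg's eigenvalue conjecture for the PSHT, and it no longer involves finite maps.

\begin{question}
Is $\Lambda_1=1/4$ for every $\theta\in(0,1/2)$?
\end{question}

The following heuristic suggests that the Markov property alone cannot settle this. Colour the vertices by percolation in the phase, found in \cite{Ray} for the half plane, in which both colours have infinite clusters. Then stretch the conformal structure strongly across the interfaces. The model is still Markovian, but the colour of the surrounding infinite cluster should be close to a function of small energy. So a proof would have to use the fact that the faces are equilateral.

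\subsection{Open questions}

Our entropy estimates have errors $e^{o(n)}$, which are too large when the genus is $o(n)$.

\begin{question}
Does the number of eigenvalues below $1/4-\varepsilon$ stay bounded when $g_n\to\infty$ and $g_n/n\to0$?
\end{question}

The forest used in Section 4 is not explicit, and so our proofs give no rates.

\begin{question}
How does $K(\theta,\varepsilon)$ in Theorem \ref{thm:main} depend on $\varepsilon$? Does $\lambda_k(X_n)$ converge at a polynomial rate?
\end{question}

\appendix
\section{Proof of Lemma \ref{lem:psht}}\label{sec:app}

We use the following facts from \cite{BL}. The ratios $C_{p+1}/C_p$ are bounded. The parameter $\kappa$ is almost surely a measurable function of $\T_\kappa$. If a random triangulation of the plane is such that the probability of containing $t$ depends only on the perimeter and the number of vertices of $t$, then it is a mixture of the $\T_\kappa$ \cite[Theorem 2]{BL}.

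Coning off the hole shows that there are at most $(v+1)\,\tau(v-1,0)$ rooted planar triangulations with $v\ge2$ vertices and one hole. Since $\kappa(\theta)<\kappa_c$, \eqref{eq:markov}, \eqref{eq:upper} and Borel--Cantelli show that almost surely all but finitely many $t\subset\T$ have $p\ge cv$. So only finitely many loops surround the root. Also the dual graph has anchored expansion, and hence it is transient \cite{Tho}. The same then holds for the graph on darts.

\begin{proof}[Proof of (i)]
Let $E$ be an event of positive probability that does not depend on the root. Choose events $E_j$ that depend on finite neighbourhoods, with $\P(E\triangle E_j)\le2^{-j}$. Run simple random walk on the darts. By the ergodic theorem, the frequency with which the walk sees $E_j$ exists, and it tends to $\one_E$ almost surely as $j\to\infty$. This holds from every starting dart.

Suppose that two transient triangulations have this property and agree outside finite sets. From a suitable dart, the walk avoids these sets forever with positive probability, and then it sees the same frequencies in both. So $\one_E$ takes the same value on the two triangulations.

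Let $t$ and $t'$ have the same $p$ and $v$. By \eqref{eq:markov}, replacing $t$ by $t'$ is a measure preserving map from $\{t\subset\T\}$ to $\{t'\subset\T\}$. We have just seen that it preserves $E$ almost surely. So, conditioned on $E$, the triangulation $\T$ is a mixture of the $\T_\kappa$. Its parameter is almost surely $\kappa(\theta)$. Hence the conditioning does not change the law, and $\P(E)=1$.
\end{proof}

\begin{proof}[Proof of (ii)]
The map $T_n$ has $n+2-2g_n$ vertices and $6n$ darts, so the first formula follows from Theorem \ref{thm:BL}. For the second, peel edges at the root vertex until it is swallowed. Since $C_p/C_{p+1}$ is bounded below, this happens within any two steps with probability bounded below. So the number of steps has an exponential tail, and so do the perimeters that occur. Each step fills at most one hole, with a Boltzmann triangulation whose mean size is $O(p^2)$ when its perimeter is $p$. The revealed map contains all edges at the root vertex, and it has finite mean size.
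\end{proof}

\begin{proof}[Proof of (iii)]
Each loop bounds a finite disc. By unimodularity, finitely many loops surround each face, so every such disc lies in a maximal one. By (i) and mass transport there are infinitely many maximal loops. Erase the contents of all of them, except the one containing the root if there is one. By \eqref{eq:markov}, given what remains, the contents are independent Boltzmann triangulations of the $1$-gon.

An automorphism of $\T$ induces an automorphism of the map outside the maximal loops. There are countably many of the latter, and each non-trivial one acts freely on darts, so it moves every maximal loop. It extends to $\T$ only if infinitely many disjoint pairs of independent non-constant variables coincide. This has probability $0$.
\end{proof}

\end{document}
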